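\documentclass[12pt]{article}
\usepackage{latexsym,amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\GH}{\mathrm{GH}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ip}[2]{\langle \nabla #1,\nabla #2 \rangle}

\begin{document}

\title{Almost equality in the Zhong--Yang inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the optimal rate of stability in the Zhong--Yang inequality
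$\lambda_1 \ge \pi^2/D^2$ for spaces of nonnegative Ricci curvature and diameter $D$.
If $\lambda_1 \le (1+\delta)\pi^2/D^2$, then the space lies within Gromov--Hausdorff
distance $CD\sqrt{\delta}$ of a segment or a circle, where $C$ depends only on the dimension.
The theorem holds for all compact $\RCD(0,N)$-spaces,
and flat tori show that the exponent $1/2$ is sharp.
The proof combines Klartag's needle decomposition with a commutator estimate for the heat kernel.
Some remaining questions are listed at the end.
\end{abstract}

\section{Introduction}

Many sharp inequalities under a lower Ricci curvature bound are almost rigid:
a space that nearly attains equality is close to a model space in the Gromov--Hausdorff sense.
Such statements usually come from compactness or from the methods of Cheeger--Colding \cite{CC},
and the optimal rate is seldom known.
Needle decompositions have produced explicit rates for almost extremal sets and functions
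(see \cite{MO,CMS}), but these results do not estimate the Gromov--Hausdorff distance
from the space to its model.

This article concerns the spectral gap in nonnegative curvature.
For a closed Riemannian manifold with $\Ric \ge 0$ and diameter $D$,
Zhong--Yang \cite{ZY}, sharpening Li--Yau \cite{LY}, proved that the first nonzero eigenvalue
of the Laplacian satisfies
\begin{equation}\label{eq:ZY}
\lambda_1 \ge \frac{\pi^2}{D^2}.
\end{equation}
For the Neumann problem on a convex body, \eqref{eq:ZY} is the
Payne--Weinberger inequality \cite{PW,Be}.
Both are special cases of \eqref{eq:ZY} for $\RCD(0,N)$-spaces \cite{JZ,CM2}
(see Section~\ref{sc:prel} for this class).

Hang--Wang \cite{HW} proved that circles and segments are the only manifolds attaining equality.
Ketterer--Kitabeppu--Lakzian \cite{KKL} extended this to $\RCD(0,N)$-spaces,
using needles among other tools, and deduced almost rigidity by compactness, without a rate.
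For convex bodies in $\R^n$, Amato--Bucur--Fragal\`a \cite{ABF} proved a conjecture of Hang--Wang
in a stronger form: $\lambda_1-\pi^2/D^2 \ge c_n a_2^2/D^4$,
where $a_2$ is the second longest semi-axis of the John ellipsoid.
Their proof uses Euclidean convex partitions.
To our knowledge, no Gromov--Hausdorff rate has been obtained under a Ricci curvature bound,
even for smooth manifolds. We obtain the optimal one.
For a compact metric space $X$ of diameter $D$, put
\[ w(X):=\min\big\{ d_{\GH}(X,[0,D]),\ d_{\GH}(X,\R/2D\Z) \big\}. \]

\begin{theorem}[Main theorem]\label{main}
For every $N \in [2,\infty)$ there is $c_N>0$ such that
every compact $\RCD(0,N)$-space $(X,d,\omega)$ of diameter $D>0$ satisfies
\begin{equation}\label{eq:main}
\lambda_1 \ge \frac{\pi^2}{D^2} \bigg( 1+c_N \Big( \frac{w(X)}{D} \Big)^2 \bigg).
\end{equation}
The exponent $2$ of $w(X)/D$ cannot be lowered,
even among flat tori of a fixed dimension $n \ge 2$.
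\end{theorem}

The exponent does not depend on the dimension,
and no bound on the sectional curvature or the volume is assumed.
The constant $c_N$ is not explicit, because Lemma~\ref{lm:branch} is proved by compactness.

We start from the method by which Ohta--Takatsu \cite{OT} characterized equality
in the logarithmic Sobolev inequality.
One decomposes the space into Klartag's needles \cite{Kl},
identifies the extremal situation on each needle,
and then compares different needles through the Poincar\'e inequality of the whole space.
A quantitative form of this argument shows that most needles have length $(1-O(\delta))D$
and almost constant density, where $\delta$ is the relative deficit in \eqref{eq:ZY}.

A long cylinder of any width has needles of constant density,
so a further argument is needed to bound $w(X)$.
We join the beginning of one needle to the end of an independently chosen one.
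Since the diameter is almost exhausted, this geodesic makes an angle $O(\sqrt{\delta})$
with the needles it meets.
We show that two such geodesics starting close to each other, at the scale $\sqrt{\delta}D$,
tend to end close to each other.
As the endpoints are independent, a definite proportion of the needles must end
in a single ball of radius $O(\sqrt{\delta}D)$.

Theorem~\ref{main} gives an improvement of \eqref{eq:ZY} in terms of the volume,
and it contains the Neumann estimate of \cite{ABF}.

\begin{corollary}\label{cr:main}
For each $n \ge 2$ there is $c_n>0$ with the following properties.
\begin{enumerate}[{\rm (I)}]
\item
A compact connected Riemannian $n$-manifold $M$ with $\Ric \ge 0$
and empty or convex boundary satisfies
\[ \lambda_1 \ge \frac{\pi^2}{D^2}
 \bigg( 1+c_n \Big( \frac{\vol(M)}{D^n} \Big)^{2/(n-1)} \bigg), \]
and the exponent $2/(n-1)$ is sharp.
\item
{\rm (\cite{ABF})}
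A convex body in $\R^n$ containing a two-dimensional disc of radius $a$ satisfies
$\lambda_1 \ge \pi^2/D^2+c_n a^2/D^4$.
\end{enumerate}
\end{corollary}

Section~\ref{sc:prel} states the results that we quote.
Theorem~\ref{main} and Corollary~\ref{cr:main} are proved in Section~\ref{sc:proof},
and Section~\ref{sc:outro} collects some open questions.

\section{Preliminaries for $\RCD(0,N)$-spaces}\label{sc:prel}

From now on, $(X,d,\omega)$ is a compact $\RCD(0,N)$-space with more than one point,
$N \in [2,\infty)$, and $\omega$ is a probability measure of full support.
See \cite{AGS,EKS} for the definition.
Examples are convex bodies and compact weighted Riemannian manifolds with $\Ric_N \ge 0$
and empty or convex boundary (see \cite{Ha}); in these cases the Laplacian is the Neumann one.
The letters $c,C$ denote positive constants depending only on $N$,
which may change from line to line.

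\subsection{Geometry and calculus}

The space $X$ is geodesic and satisfies the Bishop--Gromov inequality \cite{St}
\begin{equation}\label{eq:BG}
\omega\big( B_{r'}(x) \big) \le (r'/r)^N \omega\big( B_r(x) \big), \qquad 0<r \le r'.
\end{equation}
For each $y \in X$, almost every $x$ is joined to $y$ by a unique minimal geodesic
$\eta_{xy}:[0,1] \longrightarrow X$,
and the \emph{measure contraction property} holds \cite{St,GRS}:
\begin{equation}\label{eq:MCP}
\big( x \longmapsto \eta_{xy}(t) \big)_{\sharp}\omega \le (1-t)^{-N}\omega,
 \qquad t \in [0,1).
\end{equation}

For a Lipschitz function $\phi$, let $|\nabla\phi|$ be its pointwise slope,
and define $\ip{\phi}{\psi}$ by polarization.
The slope coincides almost everywhere with the minimal weak upper gradient \cite{Ch}.
Thus $\ip{\phi}{\psi}$ is almost everywhere bilinear and obeys the Leibniz and chain rules.
If $u$ is a $1$-Lipschitz function and $\sigma$ is a $1$-Lipschitz curve, then
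\begin{equation}\label{eq:angle}
\big| (\phi \circ \sigma)'(t)-\ip{u}{\phi}(\sigma(t)) \big|
 \le |\nabla\phi|(\sigma(t)) \sqrt{2-2(u \circ \sigma)'(t)},
\end{equation}
provided that the derivatives exist and $\sigma(t)$ is outside a null set
depending only on $u$ and $\phi$.
Indeed, the slope at $\sigma(t)$ is then a Hilbert seminorm on the span of $u$ and $\phi$.
The functional $\psi \longmapsto (\psi \circ \sigma)'(t)$ is represented by a vector $\xi$
with $|\xi| \le 1$, and $|\xi-\nabla u|^2 \le 2-2(u \circ \sigma)'(t)$.

Two facts on possibly noncompact spaces will be used in Lemma~\ref{lm:branch}.
First, a sequence of pointed $\RCD(0,N)$-spaces, whose unit balls about the base points
have measures bounded away from $0$ and $\infty$,
subconverges to an $\RCD(0,N)$-space in the pointed measured Gromov--Hausdorff sense \cite{GMS}.
The second fact is Gigli's extension \cite{Gi} of the splitting theorem in \cite{CC}.

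\begin{theorem}[Splitting]\label{th:split}
An $\RCD(0,N)$-space containing a line is isomorphic, as a metric measure space,
to the product of $\R$ and an $\RCD(0,N-1)$-space $X'$.
The line corresponds to $\R \times \{x'\}$ for some $x' \in X'$.
\end{theorem}

\subsection{Heat flow}

Let $P_t$ be the heat semigroup and $H_t(x,y)$ its kernel,
which is symmetric and Lipschitz for each $t>0$.
For a finite measure $\theta$ we write $P_t\theta(x):=\int_X H_t(x,\cdot) \,d\theta$.
Every Lipschitz function $\phi$ satisfies the Bakry--\'Emery estimate \cite{Sa}
\begin{equation}\label{eq:BE}
|\nabla P_t\phi| \le P_t|\nabla\phi| \qquad \text{almost everywhere}.
\end{equation}
The following bounds are due to Jiang--Li--Zhang \cite{JLZ} in this generality.

\begin{theorem}[Heat kernel bounds]\label{th:heat}
For $t>0$ and $x,y \in X$,
\[ \frac{c\,\e^{-d(x,y)^2/(3t)}}{\omega(B_{\sqrt{t}}(y))} \le H_t(x,y)
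 \le \frac{C\e^{-d(x,y)^2/(5t)}}{\omega(B_{\sqrt{t}}(y))}. \]
The same upper bound holds for $\sqrt{t}\,|\nabla H_t(\cdot,y)|(x)$ at almost every $x$.
\end{theorem}

Together with \eqref{eq:BG}, these bounds give
\begin{equation}\label{eq:H}
H_t \le CH_{t'} \quad (2t \le t' \le 10t), \qquad
|\nabla H_t(\cdot,y)| \le \frac{C}{\sqrt{t}} H_{2t}(\cdot,y),
\end{equation}
and
\begin{equation}\label{eq:tail}
\int_{X \setminus B_r(x)} H_t(x,\cdot) \,d\omega \le C\e^{-r^2/(10t)}.
\end{equation}

\subsection{Needle decompositions}

We use Klartag's theorem \cite{Kl} in the form extended by Cavalletti--Mondino
\cite[Theorem~5.1]{CM1}.

\begin{theorem}[Needle decompositions]\label{th:needle}
Let $f \in L^1(\omega)$ have mean zero.
There are a $1$-Lipschitz function $u$, a partition $L$ of a subset of $X$ of full measure,
a probability measure $\nu$ on $L$, and a measurable family of probability measures
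$\omega^{\ell}$ concentrated on $\ell \in L$, with the following properties.
\begin{enumerate}[{\rm (i)}]
\item
$\omega=\int_L \omega^{\ell} \,\nu(d\ell)$.
\item
For $\nu$-almost every $\ell$, either $\ell$ is a point, or
$u$ maps $\ell$ isometrically onto an interval and
$u_{\sharp}\omega^{\ell}$ has a log-concave density $h_{\ell}$.
\item
$\int_{\ell} f \,d\omega^{\ell}=0$ for $\nu$-almost every $\ell$.
\end{enumerate}
\end{theorem}

The function $u$ is called the \emph{guiding function}.
We parametrize (the closure of) a nondegenerate needle so that $u(\ell(t))=t$,
and a prime denotes the derivative in $t$.
By \eqref{eq:angle}, for each Lipschitz function $\phi$,
\begin{equation}\label{eq:along}
|\nabla u|=1, \qquad \ip{u}{\phi}=\phi'
\end{equation}
almost everywhere on the union of the nondegenerate needles.

\section{Proof of Theorem~\ref{main}}\label{sc:proof}

Rescale the distance so that $D=\pi$, and write $\lambda:=\lambda_1 \ge 1$.
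To prove \eqref{eq:main}, we take $\delta>0$ with $\lambda \le 1+\delta$ and show that
\begin{equation}\label{eq:goal}
w(X) \le C\sqrt{\delta}.
\end{equation}
Since $w(X) \le \pi$, we may assume that $\delta$ is smaller than any given constant
depending only on $N$. For $t \in [0,\pi]$, put $\beta(t):=\min\{t,\pi-t\}$.

\subsection{Localization of the eigenfunction}

Let $f$ be an eigenfunction for $\lambda$ with $\max|f|=1$.
From $f=\e^{\lambda}P_1f$ and Theorem~\ref{th:heat} we see that $f$ is $C$-Lipschitz.
Then \eqref{eq:BG}, applied at a maximum point of $|f|$, gives $\int_X f^2 \,d\omega \ge c$.

Apply Theorem~\ref{th:needle} to $f$, and normalize $u$ by $\min u=0$.
Thus $0 \le u \le \pi$. Define
\[ m_{\ell}:=\int_{\ell} f^2 \,d\omega^{\ell}, \qquad
 \delta_{\ell}:=\int_{\ell} \big( |\nabla f|^2-f^2 \big) \,d\omega^{\ell}+\delta m_{\ell},
 \qquad \ve_{\ell}:=\frac{\delta_{\ell}}{m_{\ell}}, \]
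with $\ve_{\ell}:=\infty$ if $m_{\ell}=0$.
The last case includes the degenerate needles.
The one-dimensional Payne--Weinberger inequality, which follows from \eqref{eq:squares} below,
gives $\delta_{\ell} \ge 0$ and $\ve_{\ell} \ge \delta$. Moreover,
\begin{equation}\label{eq:total}
\int_L \delta_{\ell} \,\nu(d\ell)=(\lambda-1+\delta)\int_X f^2 \,d\omega \le 2\delta.
\end{equation}

\subsection{Estimates on a single needle}

\begin{lemma}\label{lm:1D}
There are universal constants $\ve_0 \in (0,1)$ and $C_0$ with the following property.
Let $\mu=h\,dt$ be a log-concave probability measure whose support is an interval
$\bar{I} \subset [0,\pi]$, with $h=0$ outside $\bar{I}$.
Suppose that $0<\ve \le \ve_0$ and that a Lipschitz function $g$ satisfies
\[ \int g \,d\mu=0, \qquad \int g^2 \,d\mu=1, \qquad \int (g')^2 \,d\mu \le 1+\ve. \]
Then the following hold.
\begin{enumerate}[{\rm (i)}]
\item
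$h \le C$ everywhere, and $h \ge c$ on $J:=[C_0\ve,\pi-C_0\ve]$.
\item
Let $h'$ be the distributional derivative of $h$ on $\R$.
Then $|h'|(\R) \le C$, and there is $\kappa \in \R$ such that
$|\kappa| \le C\sqrt{\ve}$ and $\int \beta \,d|h'+\kappa\mu| \le C\ve$.
\item
There is $a \in [-C,C]$ such that $\zeta:=g-a\cos t$ satisfies
$\int (\zeta^2+(\zeta')^2) \,d\mu \le C\ve$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $h=\e^{-V}$ on the interior $I$ of $\bar{I}$.
The function $V$ is convex, so $V''$ is a nonnegative measure.
We use a dual form of the substitution in \cite{PW}:
\[ v(t):=-\frac{1}{\sqrt{h(t)}} \int_0^t gh \,dr \quad (t \in I),
 \qquad v:=0 \ \text{outside}\ I. \]
Then $v'-V'v/2=-\sqrt{h}g$ on $I$.
Both $v$ and $V'v^2$ tend to $0$ at each endpoint of $I$.
This is clear if $V'$ is bounded near the endpoint.
Otherwise $|V'| \to \infty$, and the mass between $t$ and the endpoint is at most $h(t)/|V'(t)|$,
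so that $v^2 \le \|g\|_{\infty}^2 h/(V')^2$.
Integration by parts now gives
\[ 1=\int_I (v')^2 \,dt+\int_I v^2 \bigg( \frac{(V')^2}{4}\,dt+\frac{V''(dt)}{2} \bigg),
 \qquad \int_I \sqrt{h}g'v \,dt=1. \]
In particular $v \in W^{1,2}_0(0,\pi)$, and
\begin{equation}\label{eq:squares}
\begin{split}
\int (g')^2 \,d\mu-1
&=\int_I \big( \sqrt{h}g'-v \big)^2 \,dt+\int_0^{\pi} \big( (v')^2-v^2 \big) \,dt \\
&\quad +\int_I v^2 \bigg( \frac{(V')^2}{4}\,dt+\frac{V''(dt)}{2} \bigg).
\end{split}
\end{equation}
The three terms on the right are nonnegative, so each is at most $\ve$.

Expand $v$ in a sine series and write $v=a_0\sin t+v_1$, where $v_1$ collects the higher modes.
Then $\|v_1'\|_2^2 \le 4\ve/3$, whence $|v_1| \le 2\sqrt{\ve\beta}$.
Since $1-\ve \le \|v'\|_2^2 \le 1$, we have $1/2 \le |a_0| \le 1$ for small $\ve_0$.
Therefore $|v| \ge \beta/4$ on $J$ if $C_0$ is large. It follows that $J \subset I$ and
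\[ \int_J \beta^2 \big( (V')^2 \,dt+V''(dt) \big) \le C\ve. \]

Let $\kappa$ be the right derivative of $V$ at $\pi/2$.
Integrating $V''$ from $\pi/2$, and using Fubini's theorem for the second inequality, we get
\begin{equation}\label{eq:V'}
|V'-\kappa| \le \frac{C\ve}{\beta^2} \ \text{ on } J, \qquad
 \int_J \beta|V'-\kappa| \,dt \le C\ve.
\end{equation}
Comparison with the $L^2$-bound for $V'$ on $[\pi/4,3\pi/4]$ gives $|\kappa| \le C\sqrt{\ve}$.
Hence
\begin{equation}\label{eq:V}
|V-V(\pi/2)| \le C\big( \sqrt{\ve}+\ve/\beta \big) \le C \quad \text{on } J.
\end{equation}
Thus $h$ is comparable to $h_0:=h(\pi/2)$ on $J$.
We have $V' \ge \kappa$ to the right of $J$ and $V' \le \kappa$ to the left,
so $h \le Ch_0$ everywhere. As $\int h \,dt=1$, this proves (i).

Since $h$ is unimodal, $|h'|(\R)=2\sup h \le C$.
On $J$ we have $h'+\kappa\mu=(\kappa-V')\mu$, while $\beta \le C_0\ve$ outside $J$.
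So (ii) follows from \eqref{eq:V'}.

Finally, \eqref{eq:V} and (i) give $\|\sqrt{h/h_0}-1\|_{L^2(0,\pi)}^2 \le C\ve$.
By \eqref{eq:squares} and $\sqrt{h}g=-v'+V'v/2$,
\[ \big\| \sqrt{h}g+a_0\cos t \big\|_{L^2(I)}^2
 +\big\| \sqrt{h}g'-a_0\sin t \big\|_{L^2(I)}^2 \le C\ve. \]
This proves (iii) with $a=-a_0/\sqrt{h_0}$.
\end{proof}

We note a consequence of (ii).
If $G$ is Lipschitz on $\bar{I}$ and $|G| \le b\beta$ for a constant $b$,
then $\int G' \,d\mu=-\int G \,dh'$ yields
\begin{equation}\label{eq:G}
\bigg| \int G' \,d\mu \bigg| \le C\sqrt{\ve}\,\bigg| \int G \,d\mu \bigg|+Cb\ve.
\end{equation}

\subsection{Comparison between needles}

Estimate \eqref{eq:total} says little about the needles on which $f$ is small.
We show that these are rare.
As in \cite{OT}, we compare averages over different needles by means of the Poincar\'e inequality
on $X$. We apply it to the function $|\nabla f|^2+\lambda f^2$
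familiar from the gradient estimates of \cite{LY,HW}.

\begin{proposition}\label{pr:eps}
We have $\int_L \min\{\ve_{\ell},1\} \,\nu(d\ell) \le C\delta$.
\end{proposition}

\begin{proof}
Put $\Phi(x,y):=3x^4-6x^2y^2-y^4$. We first claim that
\begin{equation}\label{eq:Phi}
\int_{\ell} \Phi(f,|\nabla f|) \,d\omega^{\ell} \le C\delta_{\ell}.
\end{equation}
If $\ve_{\ell}>\ve_0$, the left-hand side is at most $3m_{\ell} \le C\delta_{\ell}$.
Otherwise Lemma~\ref{lm:1D} applies to $g=f/\sqrt{m_{\ell}}$ with $\ve=\ve_{\ell}$.
Thus on $\ell$ we can write
\[ f=a\cos t+\zeta, \qquad a^2 \le Cm_{\ell} \le C, \qquad
 \int_{\ell} \big( \zeta^2+(\zeta')^2 \big) \,d\omega^{\ell} \le C\delta_{\ell}. \]
Let $B(t):=12\cos^2t\sin t+4\sin^3t$.
At the point $(a\cos t,-a\sin t)$ we have
\[ \partial_x\Phi=a^3B', \qquad \partial_y\Phi=a^3B, \qquad \Phi=\frac{a^4}{4}(B\cos t)'. \]
Since $a,f,f'$ are bounded by $C$, Taylor's formula gives
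\[ \Phi(f,|\nabla f|) \le \Phi(f,f')
 \le \frac{a^4}{4}(B\cos t)'+a^3(B\zeta)'+C\big( \zeta^2+(\zeta')^2 \big). \]
The function $B\cos t$ is odd about $\pi/2$, so it has a primitive vanishing at $0$ and $\pi$.
Applying \eqref{eq:G} to this primitive, we find
$|\int_{\ell} B\cos t \,d\omega^{\ell}| \le C\sqrt{\ve_{\ell}}$.
We then apply \eqref{eq:G} to $B\cos t$ and to $B\zeta$, which are both bounded by $C\beta$.
This bounds the left-hand side of \eqref{eq:Phi} by
\[ Ca^4\ve_{\ell}+C|a|^3\big( \sqrt{\ve_{\ell}\delta_{\ell}}+\ve_{\ell} \big)+C\delta_{\ell}
 \le C\delta_{\ell}, \]
as claimed.

Next put $\Gamma:=|\nabla f|^2$.
By \eqref{eq:BE} we have $|\nabla f|-P_t|\nabla f| \le \lambda t|\nabla f|$.
The symmetry of $H_t$ and the inequality $(x-y)(x^3-y^3) \ge \frac{3}{4}(x^2-y^2)^2$
(the Stroock--Varopoulos argument) then give
\[ \frac{3}{4}\int_X \Gamma(\Gamma-P_t\Gamma) \,d\omega
 \le \int_X |\nabla f|^3 \big( |\nabla f|-P_t|\nabla f| \big) \,d\omega
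 \le \lambda t\int_X \Gamma^2 \,d\omega. \]
Dividing by $t$ and letting $t \to 0$, we see that $\Gamma \in W^{1,2}(X)$
and that its weak gradient satisfies
$\int |\nabla\Gamma|^2 \le \frac{4\lambda}{3}\int \Gamma^2$.
Testing the eigenvalue equation against $f^3$ and $f\Gamma$ gives
\[ 3\int f^2\Gamma=\lambda\int f^4, \qquad
 \int f\ip{f}{\Gamma}=\lambda\int f^2\Gamma-\int \Gamma^2, \]
all integrals being taken with respect to $\omega$.
Therefore $Y:=\Gamma+\lambda f^2$ satisfies
\[ \int |\nabla Y|^2 \le \frac{8\lambda}{3}\int \big( \lambda^2f^4-\Gamma^2 \big)
 =\frac{8\lambda}{3}\int \big( 3\lambda^2f^4-6\lambda f^2\Gamma-\Gamma^2 \big) \le C\delta. \]
The last step uses $|\lambda-1| \le \delta$, \eqref{eq:Phi} and \eqref{eq:total}.

The mean of $Y$ is $\bar{Y}=2\lambda\int f^2 \ge c$.
Set $Y_{\ell}:=\int_{\ell} Y \,d\omega^{\ell}$.
By Jensen's inequality on the needles and the Poincar\'e inequality on $X$,
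\[ \int_L (Y_{\ell}-\bar{Y})^2 \,\nu(d\ell) \le \int_X (Y-\bar{Y})^2 \,d\omega \le C\delta. \]
Hence $3m_{\ell}+\delta_{\ell} \ge Y_{\ell} \ge \bar{Y}/2$
outside a set of $\nu$-measure at most $C\delta$. For such $\ell$,
\[ \min\{\ve_{\ell},1\} \le \frac{4\delta_{\ell}}{3m_{\ell}+\delta_{\ell}} \le C\delta_{\ell}, \]
and \eqref{eq:total} completes the proof.
\end{proof}

We translate this into properties of the guiding function.
Let $L_0:=\{\ve_{\ell} \le \ve_0\}$, and let $Z$ be the complement of the union of the needles
in $L_0$. Then $\omega(Z) \le C\delta$, and Lemma~\ref{lm:1D}(i) gives
\begin{equation}\label{eq:slab}
\omega\big( \{|u-t| \le r\} \big) \le Cr, \qquad \omega\big( B_r(x) \big) \le Cr
 \qquad (t \in \R,\ x \in X,\ r \ge \delta).
\end{equation}
Regard $|h'_{\ell}|$ as a measure on the closure of $\ell$, and put
$\theta:=\int_{L_0} |h'_{\ell}| \,\nu(d\ell)$.
By \eqref{eq:along} and integration by parts on the needles,
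every Lipschitz function $\phi$ satisfies
\begin{equation}\label{eq:Lap}
\bigg| \int_X \ip{u}{\phi} \,d\omega \bigg|
 \le \int_X |\phi| \,d\theta+\int_Z |\nabla\phi| \,d\omega.
\end{equation}
Lemma~\ref{lm:1D}(ii) and Proposition~\ref{pr:eps} give
\begin{equation}\label{eq:theta}
\theta(X) \le C, \qquad
\theta\big( \{\beta(u) \ge \sqrt{\delta}\} \big)
 \le C\int_{L_0} \Big( \sqrt{\ve_{\ell}}+\frac{\ve_{\ell}}{\sqrt{\delta}} \Big) \,\nu(d\ell)
 \le C\sqrt{\delta}.
\end{equation}

\subsection{The heat kernel along needles}

Let $\Lambda \ge 2$ be an integer, and put
\[ R:=\Lambda^2\sqrt{\delta}, \qquad s:=R^2, \qquad U_j:=\{\beta(u) \ge jR\}. \]
We will fix $\Lambda$, depending only on $N$, in the proof of Lemma~\ref{lm:pair}.
Until then the constants $c,C$ are independent of $\Lambda$,
and $\delta$ is so small that $(\Lambda+2)R \le 1$.

The function
\[ \cK(x,y):=\ip{u}{H_{2s}(\cdot,y)}(x)+\ip{u}{H_{2s}(x,\cdot)}(y) \]
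is the rate of change of $H_{2s}(x,y)$ when both points move along their needles.
We show that it is small away from the two ends.
This is a commutator estimate in the spirit of Ambrosio--Trevisan \cite{AT}.
The heat regularization of a distance-like function follows Colding--Naber \cite{CN},
and the use of a kernel in place of the distance along a flow follows Bru\`e--Semola \cite{BS}.

\begin{proposition}\label{pr:comm}
We have $\int_{U_{\Lambda}}\int_{U_{\Lambda}} |\cK| \,d\omega\,d\omega \le C/\Lambda$.
\end{proposition}

\begin{proof}
Put $\bar{\theta}:=\theta+R^{-1}\omega|_Z$ and $G:=P_{10s}\bar{\theta}$.
By \eqref{eq:theta}, we can write $\bar{\theta}=\theta_1+\theta_2$,
where $\theta_1(X) \le C\sqrt{\delta}$, $\theta_2(X) \le C$,
and $\theta_2$ is concentrated on $X \setminus U_1$.
For $S_j:=U_j \setminus U_{j+1}$, \eqref{eq:slab} and \eqref{eq:tail} give
\[ \omega(S_j) \le CR, \qquad \int_{S_j} P_{10s}\theta_2 \,d\omega \le C\e^{-cj^2}. \]
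We sum over $j \ge \Lambda-1$.
Using the Cauchy--Schwarz inequality on $X$ for $\theta_1$ and on each $S_j$ for $\theta_2$,
we obtain
\begin{equation}\label{eq:Gint}
\begin{split}
\int_{U_{\Lambda-1}} G \,d\omega
 &\le C\sqrt{\delta}+C\e^{-c\Lambda^2} \le \frac{C}{\Lambda}, \\
\int_{U_{\Lambda-1}} \sqrt{RG} \,d\omega
 &\le C\big( R\sqrt{\delta} \big)^{1/2}+CR\e^{-c\Lambda^2} \le \frac{CR}{\Lambda}.
\end{split}
\end{equation}

We next compare $u$ with $P_su$. Set
\[ \psi:=u-P_su, \qquad q:=1-\ip{u}{P_su}. \]
By \eqref{eq:tail} and \eqref{eq:BE}, we have $|\psi| \le CR$ and $|\nabla P_su| \le 1$.
Moreover, almost everywhere,
\begin{equation}\label{eq:q}
|\nabla\psi|^2+\big( 1-|\nabla P_su|^2 \big) \le 2q, \qquad
 q \le \ip{u}{\psi}+\mathbf{1}_Z.
\end{equation}
For $0<t \le s$, \eqref{eq:Lap} and \eqref{eq:H} give
\[ |\partial_tP_tu(x)|=\bigg| \int_X \ip{u}{H_t(x,\cdot)} \,d\omega \bigg|
 \le \frac{CR}{\sqrt{t}} P_{2t}\bar{\theta}(x). \]
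Hence
\[ P_{2s}|\psi| \le CR\int_0^s t^{-1/2}P_{2s+2t}\bar{\theta} \,dt \le CR^2G. \]
Fix $x$ and write $H:=H_s(x,\cdot)$. Then
\[ \int_X H\ip{u}{\psi} \,d\omega
 =\int_X \ip{u}{(H\psi)} \,d\omega-\int_X \psi\ip{u}{H} \,d\omega. \]
We have $|H\psi| \le CRH$ and $|\nabla(H\psi)| \le CH_{2s}(x,\cdot)$,
so the first term on the right is at most $CRG(x)$ by \eqref{eq:Lap}.
The second is at most $CR^{-1}P_{2s}|\psi|(x) \le CRG(x)$ in absolute value.
Since also $P_s\mathbf{1}_Z \le CRG$, we conclude from \eqref{eq:q} that $P_sq \le CRG$.
Theorem~\ref{th:heat} gives $P_s\mathbf{1}_{U_{\Lambda-1}} \ge c$ on $U_{\Lambda}$.
Therefore, by Jensen's inequality and \eqref{eq:Gint},
\begin{equation}\label{eq:sqrtq}
\int_{U_{\Lambda}} \sqrt{q} \,d\omega
 \le C\int_{U_{\Lambda-1}} P_s\sqrt{q} \,d\omega
 \le C\int_{U_{\Lambda-1}} \sqrt{P_sq} \,d\omega \le \frac{CR}{\Lambda}.
\end{equation}

Now fix $y$. By \eqref{eq:BE}, at almost every $x$ the quadratic form
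\[ Q(\phi):=P_s\big( |\nabla\phi|^2 \big)(x)-|\nabla P_s\phi|^2(x) \]
is nonnegative on the span of $u$ and $H_s(\cdot,y)$.
We have $Q(u) \le 2q(x)$ by \eqref{eq:q}. By \eqref{eq:H} and Theorem~\ref{th:heat},
\[ Q\big( H_s(\cdot,y) \big) \le \frac{C}{R^2}P_s\big( H_{2s}(\cdot,y)^2 \big)(x)
 \le \frac{CH_{3s}(x,y)}{R^2\omega(B_R(y))} \le \frac{C}{R^2}H_{10s}(x,y)^2. \]
The Cauchy--Schwarz inequality for $Q$ thus yields
\[ \bigg| \ip{P_su}{H_{2s}(\cdot,y)}(x)-\int_X H_s(x,\cdot)\ip{u}{H_s(\cdot,y)} \,d\omega \bigg|
 \le \frac{C\sqrt{q(x)}}{R}H_{10s}(x,y). \]
Since $|\nabla\psi|^2 \le 2q$, the same bound holds with $P_su$ replaced by $u$.
Add to it the corresponding bound with $x$ and $y$ exchanged.
The two integrals add up to
$\int_X \ip{u}{(H_s(x,\cdot)H_s(y,\cdot))} \,d\omega$, to which \eqref{eq:Lap} applies.
Hence, for almost every $(x,y)$,
\[ |\cK(x,y)| \le \frac{C}{R}\big( \sqrt{q(x)}+\sqrt{q(y)} \big)H_{10s}(x,y)
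 +C\int_X H_{2s}(x,\cdot)H_{2s}(y,\cdot) \,d\bar{\theta}. \]
The integral of the right-hand side over $U_{\Lambda} \times U_{\Lambda}$ is at most
$CR^{-1}\int_{U_{\Lambda}} \sqrt{q} \,d\omega+C\int_{U_{\Lambda}} G \,d\omega$.
By \eqref{eq:sqrtq} and \eqref{eq:Gint}, this is at most $C/\Lambda$.
\end{proof}

\subsection{Crossing geodesics}\label{ssc:cross}

Put $\alpha:=(2\pi)^{-N}/4$.
By Proposition~\ref{pr:eps} there is $C_1=C_1(N)$ such that
$L_1:=\{\ve_{\ell} \le C_1\delta\}$ satisfies $\nu(L_1) \ge 1-\alpha$.
Let $\tau:=C_0C_1\delta$. We may assume $C_1\delta \le \ve_0$ and $2\tau \le R$.
By Lemma~\ref{lm:1D}(i), every $\ell \in L_1$ is defined on $[\tau,\pi-\tau]$,
and $h_{\ell} \ge c$ there.

The quantity
\[ A(x):=\frac{\omega(B_R(x))}{R} \]
plays the role of the cross-sectional area near $x$.
Our aim is to show that $A \ge c$ along most needles.

Call a random $1$-Lipschitz curve $\sigma:[0,\pi] \longrightarrow X$ \emph{admissible} if
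\begin{equation}\label{eq:adm}
|u(\sigma(t))-t| \le 2\tau \ \text{ for all } t, \qquad
\E\int_0^{\pi} \phi(\sigma(t)) \,dt \le C\int_X \phi \,d\omega \ \text{ for all } \phi \ge 0.
\end{equation}
We use two such curves.

\emph{The random needle.}
Choose $\ell$ according to $\nu$ conditioned on $L_1$,
and parametrize $\ell([\tau,\pi-\tau])$ by $[0,\pi]$ with constant speed.
This curve is admissible because $h_{\ell} \ge c$ on $[\tau,\pi-\tau]$.

\emph{The crossing geodesic.}
Choose two needles $\ell_0,\ell_1$ as above, and uniformly distributed
$r_0,r_1 \in [\tau,2\tau]$, all four independently.
Let $\sigma$ be the minimal geodesic, parametrized by $[0,\pi]$,
from $\ell_0(r_0)$ to $\ell_1(\pi-r_1)$.
Its endpoints are independent, and their laws are at most $C\tau^{-1}\omega$.
In particular $\sigma$ is almost surely unique.
It is $1$-Lipschitz because $D=\pi$.
As $u(\sigma(0)) \le 2\tau$ and $u(\sigma(\pi)) \ge \pi-2\tau$,
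the first condition in \eqref{eq:adm} follows.
For the second, we argue as in the segment inequality of \cite{CC}:
condition on $\sigma(\pi)$ if $t \le \pi/2$, and on $\sigma(0)$ otherwise.
By \eqref{eq:MCP}, the law of $\sigma(t)$ is at most $C\tau^{-1}\omega$.
It is also concentrated on $\{|u-t| \le 2\tau\}$,
so integration in $t$ cancels the factor $\tau^{-1}$.

An admissible curve with $\sigma(t) \in B_r(x)$ spends time at least $R$ in $B_{r+R}(x)$.
Hence, by \eqref{eq:adm} and \eqref{eq:BG},
\begin{equation}\label{eq:hit}
\Prob\big( \sigma(t) \in B_r(x) \big) \le C(1+r/R)^N A(x)
 \qquad (t \in [0,\pi],\ r>0).
\end{equation}
Put $t_0:=(\Lambda+2)R$, $t_1:=\pi-t_0$ and $T:=[t_0,t_1]$.

\begin{lemma}\label{lm:pair}
One can choose $\Lambda$ and $\Lambda'$, depending only on $N$, so that the following holds.
Let $\sigma$ be admissible, let $\tilde{\sigma}$ be an independent copy,
and let $E_t$ be the event $d(\sigma(t),\tilde{\sigma}(t))<\Lambda'R$.
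Then, with probability at least $1-\alpha$, the curve $\sigma$ satisfies
\begin{equation}\label{eq:pair}
\tilde{\Prob}(E_t \cap E_{t'}) \ge c\,\sup_{T} (A \circ \sigma)
 \qquad \text{for all}\ t,t' \in T.
\end{equation}
Here $\tilde{\Prob}$, and $\tilde{\E}$ below, refer to $\tilde{\sigma}$ with $\sigma$ fixed.
\end{lemma}

\begin{proof}
The function $k(t,t'):=H_{2s}(\sigma(t),\tilde{\sigma}(t'))$ is Lipschitz on $[0,\pi]^2$.
For $t \in T$, set
\[ F(t):=\int_{-R}^R k(t,t+r) \,dr. \]
All the points $\sigma(t)$ and $\tilde{\sigma}(t+r)$ occurring here lie in $U_{\Lambda}$.
By \eqref{eq:adm}, an admissible curve almost surely spends no time in a given null set.
Thus \eqref{eq:angle}, \eqref{eq:H} and Fubini's theorem give,
almost surely and for almost every $(t,t')$,
\[ |(\partial_t+\partial_{t'})k|
 \le \big| \cK\big( \sigma(t),\tilde{\sigma}(t') \big) \big|
 +\frac{C}{R}\big( \vartheta(t)+\tilde{\vartheta}(t') \big)
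 H_{4s}\big( \sigma(t),\tilde{\sigma}(t') \big), \]
where $\vartheta:=\sqrt{1-(u \circ \sigma)'}$ and $\tilde{\vartheta}$ is defined likewise.
By \eqref{eq:adm} we have $\int_0^{\pi} \vartheta^2 \,dt \le 4\tau$, and
$\tilde{\E}\int_0^{\pi} H_{4s}(x,\tilde{\sigma}(t')) \,dt' \le C$ for every $x$.
The same holds with the two curves exchanged.
Independence, \eqref{eq:adm} and Proposition~\ref{pr:comm} now yield
\begin{equation}\label{eq:osc}
\E\Big[ \max_T F-\min_T F \Big]
 \le C\int_{U_{\Lambda}}\int_{U_{\Lambda}} |\cK| \,d\omega\,d\omega+\frac{C\sqrt{\tau}}{R}
 \le \frac{C}{\Lambda}.
\end{equation}

We next bound $F(t_0)$ from below.
Let $\mu$ be the law of $\sigma(t_0)$; it is concentrated on $S:=\{|u-t_0| \le R\}$.
By Theorem~\ref{th:heat},
\[ \tilde{\E}F(t_0) \ge c\,\frac{\mu(B_R(x))}{A(x)} \qquad \text{at}\ x=\sigma(t_0). \]
For $b>0$, let $\{x_i\}$ be a maximal $R$-separated subset of
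$S^b:=\{x \in S \,|\, \mu(B_R(x))<bA(x)\}$.
The balls $B_R(x_i)$ cover $S^b$, and the balls $B_{R/2}(x_i)$ are disjoint.
So \eqref{eq:BG} and \eqref{eq:slab} give
\[ \mu(S^b) \le \frac{b}{R}\sum_i \omega\big( B_R(x_i) \big)
 \le \frac{Cb}{R}\,\omega\big( \{|u-t_0| \le 2R\} \big) \le Cb. \]
Hence there is $c_1=c_1(N)>0$ such that
$\tilde{\E}F(t_0) \ge 2c_1$ with probability at least $1-\alpha/2$.
We now fix $\Lambda$ so large that the right-hand side of \eqref{eq:osc} is at most $c_1\alpha/2$.
By Markov's inequality, $F_*:=\min_T F$ satisfies $\tilde{\E}F_* \ge c_1$
with probability at least $1-\alpha$. Fix a curve $\sigma$ with this property.

By \eqref{eq:adm} and \eqref{eq:tail}, we can choose $\Lambda'$ so that, for every $t \in T$,
\[ \tilde{\E}\big[ F(t)\mathbf{1}_{E_t^c} \big]
 \le C\int_{X \setminus B_{(\Lambda'-1)R}(\sigma(t))} H_{2s}(\sigma(t),\cdot) \,d\omega
 \le \frac{c_1}{4}. \]
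Then $\tilde{\E}[F_*\mathbf{1}_{E_t \cap E_{t'}}] \ge c_1/2$ for all $t,t' \in T$.
On the other hand, Theorem~\ref{th:heat} gives $F_* \le F(t'') \le C/A(\sigma(t''))$
for every $t'' \in T$. This proves \eqref{eq:pair}.
\end{proof}

From now on $\Lambda$ and $\Lambda'$ are fixed, so that $R=C\sqrt{\delta}$.

\begin{proposition}[Thin needles]\label{pr:thin}
There is $L_2 \subset L_1$ with $\nu(L_2) \ge 1-3\alpha$ such that
$A(\ell(t)) \ge c$ for all $\ell \in L_2$ and all $t \in [\tau,\pi-\tau]$.
\end{proposition}

\begin{proof}
By \eqref{eq:BG}, the values of $A$ at points within distance $CR$ of each other are comparable.

First apply Lemma~\ref{lm:pair} to the crossing geodesic.
The event $E_{t_0}$ implies $\tilde{\sigma}(0) \in B_{CR}(\sigma(t_0))$,
and $E_{t_1}$ implies $\tilde{\sigma}(\pi) \in B_{CR}(\sigma(t_1))$.
The endpoints of $\tilde{\sigma}$ are independent.
So \eqref{eq:pair} and \eqref{eq:hit} give, with probability at least $1-\alpha$,
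\[ cA(\sigma(t_0)) \le \tilde{\Prob}(E_{t_0} \cap E_{t_1})
 \le CA(\sigma(t_0))A(\sigma(t_1)). \]
Thus $A(\sigma(t_1)) \ge c$, and hence $A(\ell_1(\pi-\tau)) \ge c$.
In other words, the random needle satisfies $A \ge c$ at its terminal point
with probability at least $1-\alpha$.

Next apply Lemma~\ref{lm:pair} to the random needle, with $t=t'$.
Together with \eqref{eq:hit}, it shows that
$\inf_T (A \circ \sigma) \ge c\,\sup_T (A \circ \sigma)$ with probability at least $1-\alpha$.
Since $t_0 \le CR$, we may replace $T$ by $[0,\pi]$ here.
Both conclusions hold on a set of needles of $\nu$-measure at least
$(1-\alpha)(1-2\alpha) \ge 1-3\alpha$.
\end{proof}

\subsection{Segment or circle}

It remains to pass from most needles to all points of $X$.
The next lemma says that nothing branches off from the middle of a thin needle.

\begin{lemma}\label{lm:branch}
For $b \ge 1$ there is $\Theta=\Theta(N,b) \ge 1$ with the following property.
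Let $(X,d,\omega)$ be an $\RCD(0,N)$-space and $R>0$,
and suppose that $\omega(B_r(x)) \le br$ for all $x \in X$ and $r \ge R$.
Let $\eta:[-\Theta^2R,\Theta^2R] \longrightarrow X$ be a map such that, for all $t,t'$,
\[ \big| d(\eta(t),\eta(t'))-|t-t'| \big| \le bR, \qquad
 \omega\big( B_R(\eta(t)) \big) \ge R/b. \]
Then no point $z$ satisfies $d(z,\eta(0))=d(z,\mathrm{Im}\,\eta)=\Theta R$.
\end{lemma}

\begin{proof}
Suppose that there are counterexamples with $\Theta=\Theta_i \to \infty$.
Divide the distance, the measure and the parameter of $\eta$ by $\Theta R$.
The balls $B_{1/\Theta}(\eta(t))$ with $t \in [0,1/2] \cap (b+2)\Theta^{-1}\Z$ are disjoint,
and their total measure is at least $1/(2b(b+2))$.
For large $i$ they lie in $B_1(\eta(0))$, whose measure is at most $b$.
Hence a subsequence of the spaces, pointed at $\eta(0)$, converges to an $\RCD(0,N)$-space.
Along a further subsequence, the maps $\eta$ converge locally uniformly to a line $\eta_{\infty}$,
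and the points $z$ converge to a point at distance $1$ from this line.

Every closed neighborhood of $\eta_{\infty}([0,1/2])$ has measure at least $1/(2b(b+2))$,
and therefore so does $\eta_{\infty}([0,1/2])$ itself.
Thus the factor $X'$ in Theorem~\ref{th:split} has an atom at $x'$, and it is not a single point.
This is impossible, because the Bishop--Gromov inequality on $X'$ implies that
spheres of positive radius are null sets.
\end{proof}

By \eqref{eq:slab} and Proposition~\ref{pr:thin}, the lemma applies, with $b=b(N)$,
to subarcs of the geodesics $\gamma:=\ell|_{[\tau,\pi-\tau]}$ for $\ell \in L_2$.
Put $r:=\Theta R$ and $\rho:=(\Theta^2+\Theta)R$.
Then $\tau \le r \le \rho \le C\sqrt{\delta}$, and we may assume $\rho \le 1/100$.
Considering a nearest point on $\gamma$, we obtain the following.
\begin{itemize}
\item[$(*)$]
Every point at distance exactly $r$ from $\gamma$ lies within $\rho$ of
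$p_-:=\gamma(\tau)$ or of $p_+:=\gamma(\pi-\tau)$.
In the first case $u \le 2\rho$ at that point, and in the second $u \ge \pi-2\rho$.
\end{itemize}
Fix one such $\gamma$.
If all of $X$ lies within $5\rho$ of $\gamma$,
then $d_{\GH}(X,[0,\pi]) \le 6\rho$ and \eqref{eq:goal} holds.
So suppose that $d(z,\gamma)>5\rho$ for some $z$.
We show that $X$ is then close to a circle.

\emph{A second needle.}
Exchanging the roles of the two ends if necessary, assume $u(z) \le \pi/2$.
A minimal geodesic from $z$ to $p_+$ does not come within $\rho$ of $p_-$, since otherwise
\[ d(z,p_+) \ge d(z,p_-)+d(p_-,p_+)-2\rho>\pi+3\rho-2\tau>\pi. \]
Let $y$ be the first point of this geodesic with $u(y)=\pi/2$.
By $(*)$, the arc from $z$ to $y$ contains no point at distance $r$ from $\gamma$,
and neither does the connected set $B_1(y)$. Hence $d(y,\gamma) \ge 1$.

By \eqref{eq:BG} we have $\omega(B_{1/2}(y)) \ge (2\pi)^{-N}>3\alpha$,
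so some needle in $L_2$ meets $B_{1/2}(y)$.
Let $\hat{\gamma}$ be its restriction to $[\tau,\pi-\tau]$, with endpoints $\hat{p}_{\pm}$,
and let $\hat{\gamma}(t_*) \in B_{1/2}(y)$.
Then $\beta(t_*)>1$ and $d(\hat{\gamma}(t_*),\gamma) \ge 1/2$.
We also have $d(\gamma(t_*),\hat{\gamma})>r$.
Indeed, both geodesics are parametrized by $u$,
so the contrary would give $d(\gamma(t_*),\hat{\gamma}(t_*)) \le 2r$.
By $(*)$ and continuity,
\[ d(\hat{\gamma}(t),\gamma)>r, \qquad d(\gamma(t),\hat{\gamma})>r
 \qquad \text{whenever}\ \beta(t)>2\rho. \]

\emph{Distances between the two needles.}
Suppose $\beta(t),\beta(t')>2\rho$.
By $(*)$, a minimal geodesic from $\gamma(t)$ to $\hat{\gamma}(t')$
passes within $\rho$ of one of $p_{\pm}$, and within $\rho$ of one of $\hat{p}_{\pm}$.
In particular it meets $\{\beta(u) \le 2\rho\}$.
The latter is trivially true for the remaining $t,t' \in [\tau,\pi-\tau]$ as well.
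Since $u$ is $1$-Lipschitz, we always have
\begin{equation}\label{eq:lower}
d\big( \gamma(t),\hat{\gamma}(t') \big) \ge \min\{t+t',\,2\pi-t-t'\}-4\rho.
\end{equation}
Take $t=t'=\pi/2-3\rho$.
The geodesic cannot meet $\{u \ge \pi-2\rho\}$, as its length would then be at least $\pi+2\rho$.
It therefore contains a point within $\rho$ of $p_-$ and a point within $\rho$ of $\hat{p}_-$.
Its length is at most $\pi$, and each of the two arcs outside these points
has length at least $\pi/2-5\rho$.
So the two points are at most $10\rho$ apart, and $d(p_-,\hat{p}_-) \le 12\rho$.
In the same way $d(p_+,\hat{p}_+) \le 12\rho$.
Consequently, for all $t,t' \in [\tau,\pi-\tau]$,
\begin{equation}\label{eq:upper}
d\big( \gamma(t),\hat{\gamma}(t') \big) \le \min\{t+t',\,2\pi-t-t'\}+12\rho.
\end{equation}

\emph{Conclusion.}
Extend $\gamma$ and $\hat{\gamma}$ to $[0,\pi]$ by their endpoint values.
Define $\eta:\R/2\pi\Z \longrightarrow X$ by $\eta(t):=\gamma(t)$ for $t \in [0,\pi]$
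and $\eta(-t):=\hat{\gamma}(t)$ for $t \in (0,\pi)$.
By \eqref{eq:lower} and \eqref{eq:upper}, $\eta$ changes distances by at most $CR$.
Its image is compact, and $A \ge c$ on it.
Thus Lemma~\ref{lm:branch} applies, with a larger $b=b(N)$ and a corresponding $\Theta'$,
to the arc of $\eta$ centered at any point, provided that $(\Theta')^2R \le \pi/2$.
It follows that no point of $X$ has distance exactly $\Theta'R$ from the image of $\eta$.
Since $X$ is connected, this image is $\Theta'R$-dense.
Hence $d_{\GH}(X,\R/2\pi\Z) \le CR$.
This proves \eqref{eq:goal}, and with it \eqref{eq:main}.

\subsection{Sharpness and proof of Corollary~\ref{cr:main}}

If $X$ contains three points at mutual distance $a \le D/2$, then
\begin{equation}\label{eq:tri}
w(X) \ge a/6.
\end{equation}
Otherwise $[0,D]$ or $\R/2D\Z$ would contain three points with mutual distances in $(2a/3,4a/3)$.
These distances would have sum less than $2D$,
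so one of them would be the sum of the other two, which is absurd.

For small $\ve>0$, the flat torus $(\R/2\pi\Z) \times (\R/2\ve\Z)^{n-1}$
has $\lambda_1=1$ and $D^2=\pi^2+(n-1)\ve^2$.
Thus $\lambda_1D^2/\pi^2-1=(n-1)\ve^2/\pi^2$, while $w \ge \ve/6$ by \eqref{eq:tri}.
This shows that the exponent in \eqref{eq:main} is sharp,
and completes the proof of Theorem~\ref{main}.

A manifold $M$ as in Corollary~\ref{cr:main}(I) has $0<w(M) \le D$,
and it is covered by $CD/w(M)$ balls of radius $4w(M)$.
Bishop's inequality gives $\vol(M) \le CDw(M)^{n-1}$,
so (I) follows from \eqref{eq:main} with $N=n$.
The tori above have volume $2\pi(2\ve)^{n-1}$, which shows that the exponent is sharp.
Part (II) follows from \eqref{eq:main} and \eqref{eq:tri}.

\section{Further problems}\label{sc:outro}

We close with some questions that the proof leaves open.

\begin{enumerate}[(A)]
\item
What is the order of the best constant $c_N$ as $N \to \infty$?
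Theorem~\ref{main} fails under the sole assumption $\Ric_{\infty} \ge 0$.
Indeed, equip a planar disc of diameter $\pi$, centered at the origin, with the weight $\e^{-ky^2}$.
The test function $\sin x$ shows that $\lambda_1 \to 1$ as $k \to \infty$,
while $w$ does not change.
A dimension-free statement would have to measure the width in a way that involves $\omega$.

\item
For $K \ne 0$, the sharp lower bound for $\lambda_1$ under $\Ric_N \ge K$ and a diameter bound
is the spectral gap of a weighted interval \cite{Kr,BQ}.
Does the analogue of \eqref{eq:main} hold when the diameter stays below the Bonnet--Myers bound?
The model densities are no longer constant,
so Proposition~\ref{pr:comm} would have to allow a bounded amount of distortion.

\item
The same question can be asked for the $p$-Laplacian and for the Cheeger constant
when $\Ric \ge 0$.
After Proposition~\ref{pr:eps} the eigenfunction plays no role,
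so it would suffice to find counterparts of that proposition and of Lemma~\ref{lm:1D}(i), (ii).

\item
For the Dirichlet fundamental gap of a convex body,
\cite{ABF} bounds the excess over $3\pi^2/D^2$ from below by the sixth power of the width.
Thin rectangles show that no power smaller than two is possible.
Our argument does not decide whether the second power is correct there,
because the one-dimensional model density vanishes at the endpoints
and Lemma~\ref{lm:1D}(i) has no direct analogue.
\end{enumerate}

\end{document}
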